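\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,enumerate,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Int}{\mathrm{int}}
\newcommand{\Ext}{\mathrm{ext}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}

\title{Approximation Schemes for Longest Path\\ and Longest Cycle in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \textsc{Longest Path} problem asks for a simple path of maximum total weight in an undirected graph. In general graphs it has no constant factor approximation unless $\mathsf{P}=\mathsf{NP}$. We present a deterministic $(1-\eps)$-approximation algorithm for planar graphs with arbitrary nonnegative weights, with running time $n^{O(1/\eps)}$. To the best of our knowledge, no constant or polylogarithmic approximation ratio was known for planar graphs, even with unit weights and in quasi-polynomial time.

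The algorithm is a dynamic program over nested cycles of the graph. Its analysis uses cuts resembling the cheap cuts which Adamaszek and Wiese introduced for independent sets of rectangles. A path does not survive the removal of the pieces that a cut meets, so it has to be reassembled. We show that, after giving up an $\eps$-fraction of its weight, an optimal path can be reassembled so that it crosses each of our cuts at most twice.

We also obtain polynomial time approximation schemes in planar graphs for the longest path between two given vertices, for \textsc{Longest Cycle}, and for \textsc{Largest Bond}.
\end{abstract}

\section{Introduction}

Finding a longest simple path in a graph is among the oldest problems of combinatorial optimization, and its approximability is poorly understood. If the longest path has $k$ edges, the known polynomial time algorithms guarantee a path with only $k^{o(1)}$ edges~\cite{Gabow,GN}, and every constant approximation ratio is $\mathsf{NP}$-hard to achieve~\cite{KMR}.

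Many problems that are hard to approximate in general become much easier in planar graphs. \textsc{Independent Set} and \textsc{Dominating Set}~\cite{Baker} and the traveling salesman problem~\cite{AGKKW,Klein} all have a polynomial time approximation scheme (PTAS) there. The methods behind these results do not directly apply to \textsc{Longest Path}. They cut the graph into simple pieces and then combine the solutions of the pieces. Long paths in different pieces need not fit together to one path, and unlike a salesman's tour, a simple path cannot be repaired by visiting vertices again.

As a result, a wide gap has remained for planar graphs. The problem is $\mathsf{NP}$-hard~\cite{GJT}, but we know neither of a hardness result that excludes a PTAS nor of an algorithm with a polylogarithmic approximation ratio. In this paper we close the gap by giving a PTAS.

\subsection{Related Work}

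For general graphs, Bj\"orklund and Husfeldt~\cite{BH} gave an algorithm that finds paths of superlogarithmic length. Gabow~\cite{Gabow} and Gabow and Nie~\cite{GN} raised the guaranteed length to $\exp(\Omega(\sqrt{\log k}))$. For certain graphs of small degree, Feder, Motwani and Subi~\cite{FMS} find cycles whose length is a fixed power of the optimum. Karger, Motwani and Ramkumar~\cite{KMR} ruled out every constant ratio, and Bazgan, Santha and Tuza~\cite{BST} did so even for cubic Hamiltonian graphs. These reductions do not produce planar graphs.

For planar graphs, long cycles are guaranteed under connectivity assumptions. Every 4-connected planar graph is Hamiltonian~\cite{Tutte}, and every 3-connected planar graph has a cycle of length $\Omega(n^{\log_3 2})$~\cite{CY}. There are also exact algorithms with running time $2^{O(\sqrt n)}$~\cite{DPBF}. The approximation schemes that come from bidimensionality~\cite{DH} need the optimum to be almost additive across small separators, which fails for \textsc{Longest Path}.

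Adamaszek and Wiese~\cite{AW} obtained a quasi-polynomial time approximation scheme for independent sets of rectangles by showing that an optimal solution has \emph{balanced cheap cuts}. These are curves of small complexity which split the solution evenly and meet only a small part of its weight. The method was later applied to polygons~\cite{AHW} and to packing and covering problems in planar graphs~\cite{PLW}. In those problems the solution does not have to be connected.

Rerouting paths along concentric cycles is the basis of the irrelevant vertex technique of Robertson and Seymour~\cite{RS}. Its planar version by Adler et al.~\cite{AKKLST} studies a solution that uses as few edges outside the cycles as possible, and we make the same extremal choice. Closest to our rerouting argument is the work of Gahlawat, Rathod and Zehavi~\cite{GRZ} on cycles through $k$ prescribed vertices. They show that $O(\log k)$ concentric cycles suffice to keep such a cycle away from the center of a region without prescribed vertices. In our setting both sides of a cut contain parts of the solution that must be kept, and the cycles are nested like a tree rather than concentric.

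\subsection{Our Contribution and Techniques}

We give a deterministic algorithm which, for a planar graph with nonnegative edge weights and two vertices $s$ and $t$, finds an $s$--$t$ path of weight at least $(1-\eps)\OPT$ in time $n^{O(1/\eps)}$ (Theorem~\ref{thm:main}). Since the unweighted problem is $\mathsf{NP}$-hard, there is no fully polynomial time approximation scheme unless $\mathsf{P}=\mathsf{NP}$.

Our algorithm, RING-DP, uses Baker's decomposition of the graph into layers~\cite{Baker}. It considers the cycles in every $d$-th layer, for $d=\Theta(\log n/\eps)$. Going from the inside out, it replaces the interior of each such cycle by a single heaviest path through that interior.

The plan of the analysis resembles that of Adamaszek and Wiese~\cite{AW}. We prove, without having to be constructive, that a near-optimal solution can be separated recursively by cuts of small complexity. We allow a loss of an $O(\eps/\log n)$-fraction of the weight each time the size of a region halves. The complexity of a cut is now the number of times that the path crosses it.

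Two ingredients make this plan work for paths. The first is a rerouting argument. We protect most edges of an optimal path and choose a simplest path through the protected edges, in any order. Its unprotected pieces are called \emph{strands}. Using exchanges in the style of 2-opt~\cite{Lin}, we show that a strand which crosses many crowded cycles has at least $24$ neighboring strands. As the neighbor relation is planar, the number of strands shrinks geometrically as we move away from the protected edges.

The second ingredient deals with branching. If the nested cycles branch quickly near a cut, strands arrive from too many directions for this decay to help. We therefore give up every region which is exponentially small compared to its distance from the cut. A covering argument charges this loss to halvings of the region size. Together, the two ingredients reduce the number of crossings of every cut to at most two.

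We have not optimized the constants. We leave open whether the running time can be improved to $f(\eps)\cdot n^{O(1)}$, and whether the result extends to directed planar graphs or to graphs excluding a fixed minor.

\subsection{Problem Definition}

The input is an undirected planar graph $G=(V,E)$ with $n$ vertices, nonnegative rational edge weights $w$, and two distinct vertices $s,t$ in the same component. All paths and cycles are simple. We look for an $s$--$t$ path $P$ that maximizes $w(P):=\sum_{e\in P}w(e)$, and we denote the maximum by $\OPT$. Other variants are reduced to this one in Section~\ref{sec:variants}.

We may assume that $G$ is connected and simple, since loops are useless and only the heaviest of several parallel edges matters. We fix a plane drawing with $s$ on the unbounded face and identify subgraphs with their drawings. For a cycle $C$, the bounded and the unbounded component of $\mathbb{R}^2\setminus C$ are denoted by $\Int(C)$ and $\Ext(C)$. We assume $0<\eps<1$. Logarithms are to base $2$, and running times omit factors polynomial in the bit length of the weights.

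\section{The Algorithm RING-DP}\label{sec:alg}

Let $G_1:=G$. For $i\ge1$ let $V_i$ be the set of vertices on the unbounded face of $G_i$, and let $G_{i+1}:=G_i-V_i$. The vertices of $V_i$ have \emph{layer} $i$. A \emph{ring of layer $i$} is a cycle contained in the boundary of the unbounded face of $G_i$. An edge is a \emph{ring edge} if it lies on some ring. The following standard facts are proved in Appendix~\ref{app:alg}.

\begin{prop}\label{prop:rings}
\begin{enumerate}[a)]
\item Distinct rings of the same layer have disjoint interiors. All vertices in the interior of a ring of layer $i$ have layer greater than $i$.
\item For $i<j$, every vertex and every ring of layer $j$ lies in the interior of exactly one ring of layer $i$, called its \emph{ancestor} in layer $i$.
\item A path which consists of ring edges and has both ends on a ring $C$ is contained in $C$.
\end{enumerate}
\end{prop}

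Let $C$ be a ring. If $t\notin\Int(C)$, an \emph{ear} of $C$ is a path which has two distinct ends on $C$ and otherwise lies in $\Int(C)$. If $t\in\Int(C)$, an ear of $C$ is a path from a vertex of $C$ to $t$ which otherwise lies in $\Int(C)$.

RING-DP has an integer parameter $d\ge2$ and tries every \emph{offset} $r\in\{0,\dots,d-1\}$. The layers $r+d,r+2d,\dots$ are the \emph{cut layers}, and their rings are the \emph{cut rings}. Let $w_r$ be obtained from $w$ by setting the weight of every edge of a cut ring to zero. Layers and rings always refer to the input graph. For each offset we start with a fresh copy of $G$ and do the following.
\begin{enumerate}
\item Process the cut rings in order of non-increasing layer. For a cut ring $C$, compute an ear of $C$ of maximum $w_r$-weight in the current graph, if there is one. Delete all other vertices and edges in $\Int(C)$.
\item Compute an $s$--$t$ path of maximum $w_r$-weight in the remaining graph, if there is one.
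\end{enumerate}
The output is the path of largest $w$-weight found for any offset.

Each of these computations involves at most $2d$ consecutive layers, together with one path inside each of the next cut rings. Such a graph has treewidth $O(d)$, so a heaviest path in it can be found exactly. The details are in Appendix~\ref{app:alg}.

\begin{prop}\label{prop:time}
RING-DP with parameter $d$ runs in time $2^{O(d)}n^{O(1)}$.
\end{prop}

\section{Polynomial Time Approximation Scheme}\label{sec:ptas}

We now show that some $d=O(\log n/\eps)$ gives the approximation ratio $1-\eps$. We first define the cuts that we need and show that they suffice. Then we decide which edges of an optimal path to give up, reroute the path, and count the pieces of the new path near a cut ring.

\subsection{Cheap Cuts}

A path \emph{uses} a ring $C$ if it meets $\Int(C)$.

\begin{defn}\label{def:cheap}
An $s$--$t$ path $P$ \emph{respects} the offset $r$ if
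\begin{enumerate}[(i)]
\item for every cut ring $C$ used by $P$, the part of $P$ in $C\cup\Int(C)$ is a single subpath, consisting of one ear of $C$ and possibly edges of $C$, and
\item the cut rings used by $P$ are pairwise vertex-disjoint.
\end{enumerate}
The offset $r$ gives an \emph{$\eps$-cheap cut} if some $s$--$t$ path $P$ respects $r$ and has $w_r(P)\ge(1-\eps)\OPT$.
\end{defn}

Twice we will need the following consequence of Menger's theorem.
\begin{itemize}
\item[$(*)$] If $X$ and $Y$ are two-element sets of vertices of a cycle, then the cycle contains two vertex-disjoint paths from $X$ to $Y$. A vertex of $X\cap Y$ forms such a path by itself.
\end{itemize}

\begin{lem}\label{lem:suffices}
If some offset gives an $\eps$-cheap cut, then RING-DP returns a path of weight at least $(1-\eps)\OPT$.
\end{lem}

\begin{proof}
Consider the run for this offset $r$. We maintain an $s$--$t$ path $P$ in the current graph which has $w_r(P)\ge(1-\eps)\OPT$ and satisfies (i) and (ii) for the unprocessed cut rings. Since $w\ge w_r$, this proves the lemma.

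Suppose that $C$ is processed. If $P$ does not use $C$, then $P$ survives. Otherwise $P$ contains an ear of $C$, and the algorithm keeps an ear $Q$ of at least the same $w_r$-weight. If $t\notin\Int(C)$, the subpath in (i) has two distinct ends on $C$. We link them to the ends of $Q$ by $(*)$ and replace the subpath by $Q$ and the two links. If $t\in\Int(C)$, we replace the subpath by a path along $C$ from its first vertex to the start of $Q$, followed by $Q$. In both cases we get an $s$--$t$ path. Its weight has not decreased, because $w_r$ vanishes on $C$.

The path has changed only in the disc $C\cup\Int(C)$. Let $C'$ be an unprocessed cut ring. If $C'$ is in the same layer as $C$, the disc avoids $\Int(C')$, and by (ii) it also avoids $C'$ if $C'$ is used. If $C'$ is in a smaller layer, the disc lies in $\Ext(C')$ or in $\Int(C')$, and in the second case one ear of $C'$ has been replaced by another with the same ends. So (i) and (ii) still hold.
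\end{proof}

It remains to prove that an $\eps$-cheap cut exists. We fix the constants
\[
K:=626,\qquad \Delta:=24,\qquad L:=18K\Delta^2,
\]
and we set
\[
I:=\lceil\log n\rceil,\qquad h:=IL,\qquad B:=2h+1+\lceil4L\log(2n)\rceil,\qquad d:=\lceil3B/\eps\rceil .
\]
Then $d=O(\log n/\eps)$, and every cut layer is greater than $h+1$.

\subsection{Choosing the Protected Edges}

The \emph{size} $f(C)$ of a ring $C$ is the number of faces of $G$ in $\Int(C)$. We have $1\le f(C)\le2n$.

\begin{defn}\label{def:free}
A layer $\ell>h+1$ \emph{frees} a vertex $v$ if
\begin{enumerate}[(F1)]
\item the layer of $v$ lies in $[\ell-h,\ell+h]$, or
\item for some $i\in\{1,\dots,I\}$, the vertex $v$ has an ancestor $A$ in layer $\ell-iL$ and an ancestor $H$ in layer $\ell+iL$ such that $f(H)\le2^{-i}f(A)$.
\end{enumerate}
Given an offset, a vertex is \emph{free} if some cut layer frees it.
\end{defn}

The next lemma charges only $O(1)$ layers to each halving of the region around a vertex.

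\begin{lem}\label{lem:few-layers}
Every vertex $v$ is freed by at most $B$ layers.
\end{lem}

\begin{proof}
At most $2h+1$ layers satisfy (F1). Let $\varphi(j)$ be the logarithm of the size of the ancestor of $v$ in layer $j$. The function $\varphi$ is non-increasing and has values in $[0,\log(2n)]$. For each layer $\ell$ satisfying (F2), take a corresponding real interval $[\ell-iL,\ell+iL]$. Across this interval $\varphi$ drops by at least $i$, which is the length of the interval divided by $2L$.

Choose a minimal subfamily of these intervals with the same union. No point lies in three of its members, since among three intervals with a common point one is covered by the other two. Hence the drops across the members add up to at most $2\log(2n)$, and the union has length at most $4L\log(2n)$. The union contains $[\ell,\ell+1]$ for every layer $\ell$ satisfying (F2), so there are at most $4L\log(2n)$ such layers.
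\end{proof}

Fix an optimal path $P^*$. Given an offset, an edge is \emph{protected} if it belongs to $P^*$ and neither of its endpoints is free.

\begin{lem}\label{lem:offset}
There is an offset for which $s$ and $t$ are not free and the protected edges have total weight at least $(1-\eps)\OPT$.
\end{lem}

\begin{proof}
The vertex $s$ has layer $1$ and is never free. A layer is a cut layer for at most one offset. By Lemma~\ref{lem:few-layers}, there are thus at least $d-B\ge2B/\eps$ offsets for which $t$ is not free, and each edge of $P^*$ is unprotected for at most $2B$ of them. The claim follows by averaging.
\end{proof}

From now on $r$ is this offset.

\subsection{Rerouting the Path}

The \emph{cost} of a path is the number of its edges that are not ring edges. Let $P$ be a path of minimum cost among the $s$--$t$ paths that contain all protected edges. It exists because $P^*$ is a candidate. It may traverse the protected edges in any order and in any direction. Our goal is to show that $P$ respects $r$.

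Deleting the protected edges splits $P$ into vertex-disjoint subpaths, which we call \emph{strands}. An end of a strand is $s$, $t$, or an endpoint of a protected edge. Hence \emph{no end of a strand is free}.

In this subsection, ``ring'' means a ring whose layer differs by at most $h$ from a cut layer. All vertices of such a ring $C$ are free. The components of $P\cap C$ are the \emph{runs} of $C$. Each run is a subpath of one strand, possibly a single vertex. The subpaths of $C$ between consecutive runs are the \emph{gaps}. A gap shares only its ends with $P$. Two distinct strands are \emph{neighbors on $C$} if a gap of $C$ joins them. A strand \emph{crosses} $C$ if it has a vertex in $\Int(C)$ and a vertex in $\Ext(C)$. We call $C$ \emph{thin} if it meets at most two strands.

\begin{lem}\label{lem:runs}
Let $C$ be a ring.
\begin{enumerate}[a)]
\item If $C$ meets at least two strands, then consecutive runs of $C$ belong to different strands.
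\item If $C$ is thin, then each strand has at most one run on $C$.
\end{enumerate}
\end{lem}

\begin{proof}
a) Suppose that a gap $Q$ has both ends on a strand $a$, and let $Q'$ be the subpath of $a$ between them. Replacing $Q'$ by $Q$ gives an $s$--$t$ path through all protected edges, so $Q'$ has cost zero. By Proposition~\ref{prop:rings}c) we have $Q'\subseteq C$. Then $C=Q\cup Q'$ meets only the strand $a$, a contradiction.

b) For each strand meeting $C$, consider its subpath between its first and its last vertex on $C$. By Proposition~\ref{prop:rings}c) it suffices to show that these subpaths have cost zero. If only one strand meets $C$, its subpath can be replaced by a path in $C$, and the claim follows from the minimality of $P$.

Otherwise let the two subpaths be $P[p,q]$ and $P[q',p']$, in this order along $P$. The paths $P[s,p]$, $P[q,q']$ and $P[p',t]$ contain all protected edges, and they meet $C$ only in $p,q,q',p'$. Link $\{p,p'\}$ to $\{q,q'\}$ by $(*)$. For either pairing we obtain an $s$--$t$ path, which traverses $P[q,q']$ forwards or backwards. The links have cost zero, so by minimality the two removed subpaths do as well.
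\end{proof}

Let $X,Y,Z$ be pairwise vertex-disjoint subpaths of $P$ without protected edges. An \emph{$(X,Y,Z)$-connector} is a subpath of a ring which consists of a gap from $X$ to $Y$, a run contained in $Y$, and a gap from $Y$ to $Z$.

\begin{lem}\label{lem:connectors}
For any such $X,Y,Z$, fewer than $K$ layers contain an $(X,Y,Z)$-connector.
\end{lem}

\begin{proof}
We use the following operation. Suppose that two disjoint gaps both join the same two disjoint subpaths. To \emph{switch} along these gaps, delete from each of the two subpaths the piece between the ends of the gaps, and add the gaps.
\begin{enumerate}[(S1)]
\item Let both subpaths lie on an $s$--$t$ path. If the path meets the two gaps in the same order on both subpaths, the switch reverses the section between the deleted pieces and gives an $s$--$t$ path. Otherwise it gives an $s$--$t$ path and a disjoint cycle, each containing one of the gaps.
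\item If one subpath lies on an $s$--$t$ path and the other on a disjoint cycle, the switch merges the two into one $s$--$t$ path.
\end{enumerate}

Assume that there are $K$ connectors in distinct layers. They are pairwise disjoint, and we order them along $Y$. By the Erd\H{o}s--Szekeres theorem, a sequence of $(m-1)^2+1$ distinct numbers has a monotone subsequence of length $m$. Since $626=25^2+1$ and $26=5^2+1$, we find six connectors whose ends appear monotonically both along $X$ and along $Z$. Number them $1,\dots,6$ along $Y$. Let $x_j$ and $z_j$ be the gaps of the $j$-th connector which touch $X$ and $Z$, respectively.

Switch along $x_3$ and $x_4$. The deleted piece of $Y$ joins two different layers, so it has positive cost. If the result is a path, we stop. Otherwise, by (S1), it consists of a path and a cycle. The part of $Y$ containing the runs of connectors $1$ and $2$ lies in the component of $x_3$. The part containing the runs of connectors $5$ and $6$ lies in the other component, that of $x_4$. One of these two parts is therefore not in the component of $Z$. Accordingly we switch along $z_1,z_2$ or along $z_5,z_6$, and by (S2) we obtain a single path.

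In both cases we have kept all protected edges, added only ring edges, and deleted an edge which is not a ring edge. This contradicts the choice of $P$.
\end{proof}

\begin{lem}\label{lem:neighbors}
Let a strand $b$ cross $L$ rings of distinct layers, none of which is thin. Then at least $\Delta$ different strands are neighbors of $b$ on these rings.
\end{lem}

\begin{proof}[Proof (sketch)]
On each ring, take a run where $b$ changes sides and consider the strands of the two adjacent runs. If $b$ has few neighbors, the same pair $a,c$ occurs on $18K$ rings. For $a\ne c$ this contradicts Lemma~\ref{lem:connectors}. For $a=c$ we apply that lemma to the two parts into which an edge splits $a$. It follows that many of the rings touch $a$ in disjoint sections, so $a$ and $b$ form a double spiral. Each of these rings also meets a third strand. The rest of $P$ would then have to visit four regions which the turns of the spiral separate from each other, but it has at most three components. The full proof is in Appendix~\ref{app:neighbors}.
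\end{proof}

\subsection{Counting the Strands}

Fix a cut ring $C$, and let $\ell$ be its layer. Put $A_0:=C$, and for $1\le i\le I$ let $A_i$ be the ancestor of $C$ in layer $\ell-iL$. We define two families.
\begin{itemize}
\item For $0\le i\le I$, the set $\cS_i$ consists of the strands that have a vertex of layer at most $\ell+iL$ in $A_i\cup\Int(A_i)$. In particular, $\cS_0$ is the set of strands that meet $C$.
\item For $1\le i\le I$, the set $\cH_i$ consists of the rings of layer $\ell+iL$ in $\Int(A_i)$ whose interior contains an end of a strand.
\end{itemize}
The \emph{outer barrier of order $i$} consists of the ancestors of $C$ in the layers $\ell-iL,\dots,\ell-(i-1)L-1$. Each $H\in\cH_i$ defines an \emph{inner barrier of order $i$}, which consists of $H$ and its ancestors in the layers $\ell+(i-1)L+1,\dots,\ell+iL-1$. Every barrier has $L$ rings. Every strand that meets a ring of a barrier of order $i$ belongs to $\cS_i$. A strand \emph{crosses} a barrier if it crosses all of its rings.

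\begin{lem}\label{lem:barriers}
Let $1\le i\le I$. Then $|\cH_i|<2^i$. Moreover, if $z$ is an end of a strand $b\in\cS_{i-1}$, then one of the following holds:
\begin{itemize}
\item $z\in\Ext(A_i)$, and $b$ crosses the outer barrier of order $i$, or
\item $z\in\Int(H)$ for some $H\in\cH_i$, and $b$ crosses the inner barrier defined by $H$.
\end{itemize}
\end{lem}

\begin{proof}
Each $H\in\cH_i$ is an ancestor of a vertex which is not free, so $f(H)>2^{-i}f(A_i)$ by (F2). These rings have disjoint interiors inside $A_i$, which gives $|\cH_i|<2^i$.

Let $v$ be a vertex witnessing $b\in\cS_{i-1}$. It lies in the interior of every ring of the outer barrier of order $i$. As its layer is at most $\ell+(i-1)L$, it lies in the exterior of every ring of every inner barrier of order $i$. If $z\in\Ext(A_i)$, the first alternative follows. Otherwise the layer of $z$ is at least $\ell-iL\ge\ell-h$. Since $z$ is not free, its layer exceeds $\ell+h$ by (F1). So $z$ has an ancestor $H$ in layer $\ell+iL$. This ring belongs to $\cH_i$, and the second alternative follows.
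\end{proof}

\begin{lem}\label{lem:count}
We have $|\cS_1|\le16$.
\end{lem}

\begin{proof}
For $1\le i\le I$, consider the simple graph on $\cS_i$ in which two strands are adjacent if they are neighbors on a ring of some barrier of order $i$. This graph is planar. To see this, push each gap slightly into the interior of its ring, keeping its ends fixed. Rings of different layers are disjoint, and rings of the same layer have disjoint interiors. So the pushed gaps meet each other and the strands only at their ends, and we can contract each strand to a point. By Euler's formula, at most $6|\cS_i|/\Delta=|\cS_i|/4$ strands have degree at least $\Delta$.

By Lemma~\ref{lem:barriers}, there are at most $2^i$ barriers of order $i$, and every strand of $\cS_{i-1}$ crosses one of them. A barrier with a thin ring is crossed by at most two strands. A strand crossing a barrier without a thin ring has degree at least $\Delta$ by Lemma~\ref{lem:neighbors}. Therefore
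\[
|\cS_{i-1}|\le2^{i+1}+|\cS_i|/4 .
\]
We have $|\cS_I|\le n\le2^{I+3}$, and $|\cS_i|\le2^{i+3}$ implies $|\cS_{i-1}|\le2^{i+2}$. By downward induction, $|\cS_1|\le2^4$.
\end{proof}

\subsection{Obtaining the Cut}

\begin{lem}\label{lem:respects}
The path $P$ respects the offset $r$.
\end{lem}

\begin{proof}
Fix a cut ring $C$ and use the notation above. Since $|\cS_1|<\Delta$, Lemma~\ref{lem:neighbors} shows that every barrier of order $1$ which is crossed by a strand contains a thin ring. By Lemma~\ref{lem:barriers}, the set $\cH_1$ has at most one element, which we call $H$ if it exists.

We claim that every strand $b\in\cS_0$ has one end in $\Ext(A_1)$ and the other in $\Int(H)$. By Lemma~\ref{lem:barriers}, each end lies in one of these two regions. Suppose that both lie in the same region. Then $b$ crosses the corresponding barrier. A thin ring of this barrier separates both ends of $b$ from a vertex of $b$ on $C$. So $b$ has two runs on this thin ring, contradicting Lemma~\ref{lem:runs}b).

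It follows that all strands of $\cS_0$ cross the outer barrier of order $1$. If there is such a strand, this barrier has a thin ring, so $|\cS_0|\le2$. Hence $C$ itself is thin, and every strand of $\cS_0$ has exactly one run on $C$.

Now suppose that $P$ uses $C$. Since $s\in\Ext(C)$, some strand of $\cS_0$ enters $\Int(C)$ from its only run on $C$, and so it ends in $\Int(C)$. By the claim this end lies in $\Int(H)$, so $C$ is the ancestor of $H$ in layer $\ell$. Thus every strand of $\cS_0$ has its ends on different sides of $C$. Consequently $P$ has at most two runs on $C$ and changes sides at each of them. It has one run if $t\in\Int(C)$, and two runs otherwise. This is condition (i).

For (ii), suppose that two used cut rings share a vertex. Then they have the same layer $\ell$, the same ancestor $A_1$, and hence the same ring $H$. Both are the ancestor of $H$ in layer $\ell$, so they coincide.
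\end{proof}

No edge of a cut ring is protected, so $w_r(P)\ge(1-\eps)\OPT$ by Lemma~\ref{lem:offset}. By Lemma~\ref{lem:respects}, the offset $r$ gives an $\eps$-cheap cut. Lemma~\ref{lem:suffices} and Proposition~\ref{prop:time} now yield our main result.

\begin{thm}\label{thm:main}
For planar graphs with nonnegative edge weights, RING-DP with the parameter $d=O(\log n/\eps)$ defined above computes an $s$--$t$ path of weight at least $(1-\eps)\OPT$ in time $n^{O(1/\eps)}$.
\end{thm}

\section{Cycles, Vertex Weights and Bonds}\label{sec:variants}

In this section we derive approximation schemes for some related problems. A \emph{bond} of a connected graph is an edge cut both of whose sides induce connected subgraphs. \textsc{Largest Bond} asks for a bond of maximum weight. In general graphs it has no constant factor approximation unless $\mathsf{P}=\mathsf{NP}$~\cite{Bond}.

\begin{cor}
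In planar graphs, the following problems have deterministic $(1-\eps)$-approximation algorithms with running time $n^{O(1/\eps)}$:
\begin{enumerate}[a)]
\item \textsc{Longest Path}, with or without prescribed ends, and \textsc{Longest Cycle}, with nonnegative weights on both edges and vertices;
\item \textsc{Largest Bond} with nonnegative edge weights.
\end{enumerate}
\end{cor}

\begin{proof}
a) Add half the weight of each vertex to each of its incident edges, and drop the vertex weights. Cycles keep their weight. Every $s$--$t$ path loses the same nonnegative amount $(w(s)+w(t))/2$, so a $(1-\eps)$-approximation for the new weights is also one for the old weights. For paths without prescribed ends, try all pairs $s,t$ and all single vertices. For cycles, try every edge $e=st$, apply Theorem~\ref{thm:main} to $G-e$ if it contains an $s$--$t$ path, and add $e$ to the result. This also works for multigraphs, where loops are checked separately.

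b) The bonds of a connected plane graph are exactly the edge sets of the cycles of its dual multigraph. So the claim follows from a).
\end{proof}

\appendix

\section{Proofs from Section~\ref{sec:alg}}\label{app:alg}

\begin{proof}[Proof of Proposition~\ref{prop:rings}]
a) The interior of a ring of layer $i$ avoids the closure of the unbounded face of $G_i$. This closure contains all vertices of layer at most $i$ and all rings of layer $i$. So for two rings of layer $i$, neither meets the interior of the other. Their interiors are then disjoint or equal, and in the second case the rings coincide.

b) A vertex of layer $j>i$ belongs to $G_i$ but is not on its unbounded face. It therefore lies in a bounded face of the subgraph formed by the boundary of that face, and hence inside a cycle of this subgraph. By a) this ring is unique. A ring of layer $j$ is connected and disjoint from all rings of layer $i$, so it lies in the interior of the ancestor of any of its vertices.

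c) Let $C$ have layer $i$. Ring edges join vertices of the same layer, so the whole path lies on the boundary of the unbounded face of $G_i$. If it is not contained in $C$, it has a subpath which meets $C$ exactly in its two ends. Together with $C$, this gives three internally disjoint paths between two vertices. One of them runs inside the cycle formed by the other two and so is not on the unbounded face, a contradiction.
\end{proof}

For the running time we use three known results. A plane graph is \emph{$k$-outerplanar} if it has at most $k$ layers, and such a graph has treewidth at most $3k-1$~\cite{Bod}. For a graph of treewidth at most $k$, a tree decomposition of width $O(k)$ can be found in time $2^{O(k)}n^{O(1)}$~\cite{RS}. The third result is the following theorem. It is stated in~\cite{BCKN} for arbitrary partitions and minimum weight. Our version follows by subtracting all weights from a common upper bound.

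\begin{thm}[\cite{BCKN}]\label{thm:rank}
Let $\mathcal A$ be a family of weighted perfect matchings on a set $U$. In time $|\mathcal A|\cdot2^{O(|U|)}$ one can compute a subfamily $\mathcal A'$ with at most $2^{|U|}$ members and the following property. If $p\in\mathcal A$ and a perfect matching $q$ on $U$ together form a connected graph, then so do $q$ and some $p'\in\mathcal A'$ of at least the weight of $p$.
\end{thm}

\begin{lem}\label{lem:tw}
In a graph of treewidth at most $k$, a maximum weight path between two given vertices $u\ne v$ can be found in time $2^{O(k)}n^{O(1)}$.
\end{lem}

\begin{proof}
This is the standard application of Theorem~\ref{thm:rank}. Take a nice tree decomposition of width $O(k)$ in which each edge is introduced exactly once, and add $u,v$ to all bags. For a node $x$, let $E_x$ be the set of edges introduced in its subtree. A \emph{partial solution} is an acyclic set $F\subseteq E_x$ in which all degrees are at most $2$ and all vertices of degree $1$ are in the bag. We classify the partial solutions by their degrees on the bag, which gives $2^{O(k)}$ classes. Within a class the set $U$ of vertices of degree $1$ is fixed, and the paths of $F$ define a perfect matching $p(F)$ on $U$. The only partial solution with $U=\emptyset$ is the empty one.

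Suppose that $F\ne\emptyset$ and that a set $F'$ of edges outside $E_x$ completes $F$ to a $u$--$v$ path. Then $F'$ and an auxiliary edge $uv$ form disjoint paths whose ends define a perfect matching $q$ on $U$. For any $\tilde F$ in the class of $F$, the set $\tilde F\cup F'$ is a $u$--$v$ path if and only if $p(\tilde F)$ and $q$ together form a connected graph. So it suffices to keep, in each class, the at most $2^{|U|}$ partial solutions selected by Theorem~\ref{thm:rank}.

We proceed bottom-up. At each node we form the candidates from the solutions kept at its children, by optionally adding the introduced edge or by taking unions of pairs. We discard the candidates that are not partial solutions and reduce each class. This takes time $2^{O(k)}n^{O(1)}$ per node. At the root we return the heaviest kept solution that is a $u$--$v$ path.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:time}]
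Consider the moment when a cut ring $C$ of layer $\ell$ is processed, and take the part of the current graph in $C\cup\Int(C)$. Inside each ring of layer $\ell+d$ at most one ear is left. Remove such an ear, except for its first vertex, if it ends at $t$ in the interior. Otherwise suppress its inner vertices, so that it becomes one edge. All remaining vertices have layers in $[\ell,\ell+d]$.

After deleting the vertices of layers below $j$, the remaining drawing is contained in that of $G_j$, so the vertices of layer $j$ are on its unbounded face. Hence the graph is $(d+1)$-outerplanar and has treewidth at most $3d+2$. Restoring the ears only subdivides edges and attaches a pendant path, which preserves this bound. In the same way, the graph of Step~2 has treewidth $O(d)$, since the first cut layer is less than $2d$.

If $t\notin\Int(C)$, we find a heaviest ear by trying all pairs $u\ne v$ of vertices of $C$. For each pair we apply Lemma~\ref{lem:tw} to the edges in $\Int(C)$ that touch no vertex of $C$ other than $u$ and $v$. If $t\in\Int(C)$, we do the same for every vertex $u$ of $C$ and $v=t$. There are $d$ offsets and $O(n)$ rings, so the total time is $2^{O(d)}n^{O(1)}$.
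\end{proof}

\section{Proof of Lemma~\ref{lem:neighbors}}\label{app:neighbors}

\begin{proof}
Let $C_1,\dots,C_L$ be the rings. They are pairwise disjoint. Assume that fewer than $\Delta$ strands are neighbors of $b$ on them.

Since $b$ crosses $C_j$, it has a run $R_j$ on $C_j$ such that the edges of $b$ just before and just after $R_j$ lie on different sides of $C_j$. Let $Q_j$ consist of $R_j$ and its two adjacent gaps. As $C_j$ is not thin, it has at least three runs, so $Q_j$ is a path with distinct ends. By Lemma~\ref{lem:runs}a), both ends lie on strands other than $b$, and these strands are neighbors of $b$. By the pigeonhole principle there are strands $a$ and $c$ such that $Q_j$ joins $a$ to $c$ for at least $L/\Delta^2=18K$ indices $j$. We keep only these indices. If $a\ne c$, the paths $Q_j$ are $(a,b,c)$-connectors, contradicting Lemma~\ref{lem:connectors}. Hence $a=c$.

\emph{Finding disjoint sections of $a$.}
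Extend $Q_j$ along $C_j$ in one direction until it first reaches a vertex $y_j$ of a strand other than $a$ and $b$. Such a vertex exists because $C_j$ is not thin. Call the extended path $\sigma_j$. By Lemma~\ref{lem:runs}a), the runs that $\sigma_j$ meets before $y_j$ belong alternately to $a$ and $b$. Let $J_j$ be the shortest subpath of $a$ that contains $\sigma_j\cap a$. It contains both ends of $Q_j$ and thus at least one edge.

We claim that every edge $e$ of $a$ lies in at most $K$ of the paths $J_j$. Let $X$ and $Z$ be the two components of $a-e$. The edge $e$ lies on at most one of the rings $C_j$. For every other $j$ with $e\in J_j$, each component of $\sigma_j\cap a$ lies in $X$ or in $Z$, and both cases occur. So two components that are consecutive along $\sigma_j$ lie in $X$ and in $Z$, respectively. Between them $\sigma_j$ has exactly one run, which belongs to $b$. This part of $\sigma_j$ is an $(X,b,Z)$-connector. By Lemma~\ref{lem:connectors} there are fewer than $K$ such indices, which proves the claim.

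It follows that every vertex of $a$ lies in at most $2K$ of the paths $J_j$. Coloring these intervals greedily from left to right splits them into at most $2K$ classes of pairwise vertex-disjoint paths. One class has at least $18K/(2K)=9$ members. After renumbering, $J_1,\dots,J_9$ are pairwise vertex-disjoint and appear in this order along $a$.

\emph{Separating the rest of the path.}
For $j\in\{1,3,5,7,9\}$, let $\gamma_j$ be the cycle formed by $Q_j$ and the subpath of $a$ between the ends of $Q_j$. This subpath lies in $J_j$, and $Q_j$ meets $a$ only at its ends, so the five cycles are pairwise disjoint.

The strand $b$ meets $\gamma_j$ exactly in $R_j$. Near $R_j$ the cycles $\gamma_j$ and $C_j$ coincide, so $b$ passes there from one side of $\gamma_j$ to the other. Thus each $\gamma_j$ separates the two ends of $b$. Disjoint closed curves that all separate the same two points are linearly nested on the sphere. In particular, every component of the complement of
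\[
\Gamma:=\gamma_1\cup\gamma_3\cup\gamma_5\cup\gamma_7\cup\gamma_9
\]
is bounded by at most two of the five cycles.

Let $j\in\{2,4,6,8\}$. Consider the union of $\sigma_j$ and the part of $a$ strictly between $\gamma_{j-1}$ and $\gamma_{j+1}$. That part contains $J_j$, so the union is connected. It avoids $\Gamma$, because $\sigma_j\subseteq C_j$ and $\sigma_j\cap a\subseteq J_j$. Its closure meets both $\gamma_{j-1}$ and $\gamma_{j+1}$. Hence it lies in a component of the complement of $\Gamma$ which is bounded by exactly these two cycles. Therefore $y_2,y_4,y_6,y_8$ lie in four different components of the complement of $\Gamma$.

These four vertices belong to the graph obtained from $P$ by deleting the vertices of $a$ and $b$. This graph has at most three components. It is disjoint from $\Gamma$, since $\Gamma$ meets $P$ only in $a$ and $b$. So two of the four vertices are joined by a path that avoids $\Gamma$, a contradiction.
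\end{proof}

\end{document}
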